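\documentclass{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathsf G}
\newcommand{\se}{\mathsf e}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Nonuniqueness in law from every smooth initial condition]{Nonuniqueness in Law of Leray--Hopf Solutions from Every Smooth Initial Condition for Stochastic Hypodissipative Navier--Stokes Equations}
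\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier--Stokes equations on the three-dimensional torus with dissipation $(-\Delta)^\alpha$, $\frac12<\alpha<\frac56$, additive Wiener noise and no deterministic force. For a dense set of nondegenerate trace-class covariances, we prove that every smooth initial condition, including zero, has a continuum of Leray--Hopf solutions whose laws are mutually singular on every interval $[0,T]$. Thus an arbitrarily small noise can destroy the local uniqueness of the deterministic equation. Up to the endpoints, both the exponent $\frac56$ and the Sobolev regularity $\frac52-3\alpha$ of the noise are sharp. The proof uses the noise to sustain an anisotropic kinetic alpha effect, which makes one point of the torus act like a boundary.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the stochastic hypodissipative Navier--Stokes system on $\T^3$,
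\begin{equation}\label{NS}\tag{SNS}
\begin{cases}
du+\big(\divv(u\otimes u)+\nabla p+(-\Delta)^\alpha u\big)dt=dB,\\
\divv u=0,\qquad u(0)=u_0,
\end{cases}
\end{equation}
where $B$ is a Wiener process with a time-independent trace-class covariance $Q$. If $Q=0$ and $u_0$ is smooth, there is a smooth solution for a short time, and every Leray--Hopf solution agrees with it. Our main result, Theorem \ref{main}, shows that for $\alpha\in(\frac12,\frac56)$ one arbitrarily small noise makes Leray--Hopf solutions nonunique in law, immediately and for all smooth $u_0$ at once.

The construction has three steps. We first exhibit a linear equation $\partial_tU+(-\Delta)^\alpha U+\PP\divv(\cA(x)U)=0$, with a scale-invariant coefficient, whose solutions can be given a subcritical singularity at $x=0$ with an arbitrary amplitude $\rho(t)$. Next we produce the term $\cA U$ as the mean response of a rapidly oscillating, steadily forced flow to a slowly varying velocity $U$. Finally we replace the steady force by the mean Reynolds stress of a noise which oscillates faster still.

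Nonuniqueness for deterministic viscous flows has been reached in two ways. Convex integration gave nonunique finite-energy solutions of the Navier--Stokes equations in the work of Buckmaster and Vicol \cite{BV}. It gave nonunique Leray--Hopf solutions from special rough data for $\alpha<\frac15$ (Colombo, De Lellis and De Rosa \cite{CDD}) and for $\alpha<\frac13$ (De Rosa \cite{DR}). The second way, proposed by Jia and \v Sver\'ak \cite{JS}, is instability. Albritton, Bru\'e and Colombo \cite{ABC} used it to construct two Leray--Hopf solutions with a force that is singular at the initial time; see \cite{AC} for the planar hypodissipative case. For $\alpha=1$ and no force, Hou, Wang and Yang \cite{HWY} gave a computer-assisted construction and Hou, Qin, Song and Zhang \cite{HQSZ} an analytic one, both from data with a critical point singularity. The inverse cascade of Cheskidov, Dai and Palasek \cite{CDP} starts from smooth data but leaves the Leray--Hopf class.

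It was long hoped that noise would improve this picture. Hofmanov\'a, Zhu and Zhu \cite{HZZ1,HZZ2} proved nonuniqueness in law for $\alpha=1$, and Rehmeier and Schenke \cite{RS} and Yamazaki \cite{Y} did so for $\alpha<\frac12$. These solutions are not required to satisfy the energy inequality. In \cite{RS}, which is our starting point, the initial condition is an outcome of the construction, and uniqueness is left open both under energy constraints and for rougher noise. In the Leray--Hopf class, Bru\'e, Jin, Li and Zhang \cite{BJLZ} and Hofmanov\'a, Zhu and Zhu \cite{HZZ3} obtained nonuniqueness after adding a force of the type in \cite{ABC}. Lange, Rehmeier and Schenke \cite{LRS} obtained it without a force for transport noise, very small $\alpha$ and specially constructed data. In all these results a deterministic nonuniqueness survives the noise. Here the noise is its cause. A different harmful effect of noise, the loss of strong solutions at a no-slip wall, was found by Goodair \cite{G}.

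\subsection*{Main Result}
A \emph{covariance} is a nonnegative symmetric trace-class operator on the space $\HH$ of divergence-free, mean-zero $L^2$ fields. We call it \emph{smooth} if $\Tr[(-\Delta)^mQ]<\infty$ for all $m$. Leray--Hopf solutions are global martingale solutions which satisfy the pathwise energy inequality, see Definition \ref{defLH}.

\begin{theorem}\label{main}
Let $\alpha\in(\frac12,\frac56)$, $0\le\sigma<\frac52-3\alpha$ and $\delta_0>0$. There is a covariance $Q_*$ with $\Tr[(-\Delta)^\sigma Q_*]<\delta_0$ and the following property. For every smooth covariance $Q_0$ and every smooth $u_0\in\HH$, equation \eqref{NS} with $Q=Q_0+Q_*$ has Leray--Hopf solutions $u^a$, $a\in[0,1]$, whose laws on $[0,T]$ are mutually singular for every $T>0$. Up to an a.s.\ positive stopping time, each $u^a$ is continuous in $H^{\sigma+\alpha}$ and satisfies the energy equality.
\end{theorem}

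One may take $u_0=0$ and $Q_0=0$. If $Q_0$ is injective, so is $Q$. The conclusion therefore holds for a set of nondegenerate covariances which is dense in the trace norm. The upper bounds on $\alpha$ and $\sigma$ cannot be raised, as a standard weak--strong argument shows.

\begin{proposition}\label{sharp}
Let $\alpha\in(\frac12,1]$, and let $\Tr[(-\Delta)^\sigma Q]<\infty$ for some $\sigma\ge0$ with $\sigma>\frac52-3\alpha$. For smooth $u_0\in\HH$, all Leray--Hopf solutions driven by the same $B$ coincide up to an a.s.\ positive stopping time. For $\alpha>\frac56$ this applies to every covariance.
\end{proposition}

Omitting the last step of the construction gives a result for an autonomous deterministic equation.

\begin{theorem}\label{steady}
Let $\alpha,\sigma$ be as in Theorem \ref{main}. There is an arbitrarily small time-independent force $f\in H^{\sigma-\alpha}$, smooth away from one point, such that \eqref{NS} with $f\,dt$ in place of $dB$ has a continuum of Leray--Hopf solutions for every smooth $u_0\in\HH$. For $\alpha<\frac58$ one can take $f\in L^2$.
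\end{theorem}

Both ends of the range of $\alpha$ have a simple meaning. The critical velocity at scale $1/\lambda$ is $\lambda^{2\alpha-1}$. Sustaining it on a ball of that radius takes the power $\lambda^{6\alpha-5}$, which is summable over dyadic $\lambda$ exactly when $\alpha<\frac56$. The condition $\alpha>\frac12$ means that raising the frequency of a wave lowers its Reynolds number, and this keeps our oscillations under control. We do not treat $\alpha\le\frac12$, which includes the range of \cite{RS}, or the endpoints. Also, $Q_*$ is specially designed and not translation invariant.

Several ideas come from earlier work. A mean stress which is linear in the large-scale velocity is the anisotropic kinetic alpha (AKA) effect of Frisch, She and Sulem \cite{FSS}; see \cite{FL} for a stochastic version. Effective equations were derived from small-scale additive noise in \cite{FP,DP}, and homogenization at infinitely many scales was used by Armstrong and Vicol \cite{AV}. We write a stress as a sum of squares of waves as in convex integration \cite{DLS}. Extra solutions caused by homogeneous coefficients go back to Serrin \cite{Se}, and their Mellin analysis to Kondrat'ev \cite{Ko}.

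\subsection*{Organization of the paper}
Section 2 fixes the framework and states the local result, Theorem \ref{local}. Section 3 proves it, and Section 4 deduces the results above. Appendix \ref{appA} treats the effective linear equation. Appendix \ref{appB} proves the estimates for the Duhamel operator.

\section{Preliminaries}

\subsection{Notation}
We identify $\T^3$ with $[-\pi,\pi)^3$ and write $r=|x|$, $\hat x=x/r$ and $\langle y\rangle=1+|y|$. Throughout,
\[
A=(-\Delta)^\alpha,\qquad \theta=2\alpha-1,\qquad \gamma=\tfrac34\theta .
\]
Except in Proposition \ref{sharp}, $\theta\in(0,\frac23)$. The Leray projection is $\PP$, $(\divv S)_i=\partial_jS_{ij}$, and $f\odot g=f\otimes g+g\otimes f$. The letter $\lambda$ denotes a power of $2$, and $\Omega_\lambda=\{1/\lambda<r<2/\lambda\}$. We fix $\chi\in C_c^\infty(\{r<1\})$ with $\chi=1$ for $r\le\frac12$. Constants implicit in $\lesssim$ are deterministic and independent of the parameters $\lambda,\lambda_0,K,T$. The exponent $\kappa>0$ may change from line to line.

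\subsubsection*{Function spaces}
$W^{\beta,p}$ is the Bessel potential space and $H^\beta=W^{\beta,2}$. The Sobolev product law gives
\begin{equation}\label{tri}
\Big|\int(f\cdot\nabla g)\cdot h\Big|\lesssim\|f\|_{H^{\beta_1}}\|g\|_{H^{\beta_2}}\|h\|_{H^{\beta_3}}\qquad\text{if }\beta_i\in(\tfrac12,\tfrac32),\quad\beta_1+\beta_2+\beta_3=\tfrac52 .
\end{equation}
Let $T\in(0,1]$. For points $\bx=(t,x)$ and $\bx'=(t',x')$ of $[0,T]\times\T^3$ put $d=|t-t'|^{1/2\alpha}+|x-x'|$. For $s\in[0,1]$, let $X_s$ be the Banach space with norm
\[
\|U\|_s=\sup r^s|U(\bx)|+\sup_{0<d\le r/2}r^{s+\gamma}\frac{|U(\bx)-U(\bx')|}{d^\gamma}.
\]
We also use
\[
|V|_\lambda=\|V\|_\infty+\sup_{d>0}\frac{|V(\bx)-V(\bx')|}{(\lambda d)^\gamma},\qquad
|V|_{\lambda,3}=\sum_{j\le3}\lambda^{-j}\|\nabla^jV\|_\infty ,
\]
the latter only for time-independent $V$. From the definitions,
\begin{equation}\label{compare}
\|V\|_s\lesssim\lambda^{-s}|V|_\lambda\ \text{ if }\operatorname{supp}V\subset\{r\le2/\lambda\},\qquad
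|VU|_\lambda\lesssim\lambda^s|V|_\lambda\|U\|_s\ \text{ if }\operatorname{supp}V\subset\Omega_\lambda .
\end{equation}
An operator is \emph{causal} if its output at time $t$ depends only on its input on $[0,t]$.

\subsection{Setting and framework}
All filtrations satisfy the usual conditions.

\begin{definition}\label{defLH}
A Leray--Hopf solution of \eqref{NS} consists of a filtered probability space, a $Q$-Wiener process $B$ on it, and an adapted process $u$ such that, almost surely:
\begin{enumerate}
\item[(L1)] $u\in C_{\rm weak}([0,\infty);\HH)\cap L^2_{\rm loc}([0,\infty);H^\alpha)$;
\item[(L2)] \eqref{NS} holds when tested with smooth elements of $\HH$;
\item[(L3)] for $t_0=0$ and for almost every $t_0>0$, and for all $t\ge t_0$,
\[
\|u(t)\|_{L^2}^2+2\int_{t_0}^t\|A^{1/2}u\|_{L^2}^2\le\|u(t_0)\|_{L^2}^2+2\int_{t_0}^t(u,dB)_{L^2}+(t-t_0)\Tr Q .
\]
\end{enumerate}
\end{definition}

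The \emph{energy equality} is equality in (L3) for all $t_0\le t$. With a steady force, the last two terms are replaced by $2\int_{t_0}^t(f,u)$. The classical existence proof allows us to continue a local solution.

\begin{lemma}\label{extend}
Let $\ft$ be a bounded stopping time and $u\in C([0,\ft];H^\alpha)$ an adapted solution which satisfies the energy equality and is bounded in $L^2$ by a deterministic constant. Then there is a Leray--Hopf solution $\tilde u$, with a stopping time $\tilde\ft$, such that $(\tilde u(\cdot\wedge\tilde\ft),\tilde\ft,\tilde B)$ has the law of $(u(\cdot\wedge\ft),\ft,B)$.
\end{lemma}

\begin{proof}
Let $\Pi_n$ be the Fourier truncation. Let $y_n$ solve the Galerkin system with initial value $\Pi_nu(\ft)$ and noise $B(\ft+\cdot)-B(\ft)$. The compactness argument of \cite{FG} needs only the energy identity and the compactness of $H^\alpha\subset L^2$. It shows that $(y_n)$ is tight, locally in time, in $C_{\rm weak}\HH\cap L^2\HH\cap(L^2H^\alpha)_{\rm weak}$. Take an a.s.\ convergent Jakubowski--Skorokhod representation of a subsequence of $(u(\cdot\wedge\ft),\ft,B,y_n)$, and concatenate the limits at time $\tilde\ft$. The equation passes to the limit, and so does the independence of future increments of the noise from the past. The stochastic integrals converge in probability \cite[Lemma 2.1]{DGT}. Along a further subsequence $y_n(t_0)$ converges strongly for $t_0=0$ and for almost every $t_0$. Lower semicontinuity gives (L3) after $\tilde\ft$. Adding the energy equality gives it for earlier $t_0$.
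\end{proof}

\subsection{The Duhamel operator}
For a matrix field $S$ put
\[
\cG S(t)=-\int_0^te^{-(t-t')A}\PP\divv S(t')\,dt'=(\sG*S)(t).
\]
It annihilates fields which are constant in space, and fields which are scalar functions times $\Id$. The next three lemmas hold for $s\in[0,1]$ and are proved in Appendix \ref{appB}. Fix $q$ with $(3+2\alpha)/q<\theta-\gamma$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] If $S$ is supported in $\{r\le2/\lambda\}$, then
\[
\|\cG S\|_s\lesssim\lambda^{-s-\theta}\sup_{I}\Big(\lambda^{3+2\alpha}\int_{I\cap[0,T]}\int|S|^q\Big)^{1/q},
\]
where $I$ ranges over intervals of length $\lambda^{-2\alpha}$.
\item[(ii)] If $|S|\le\langle\lambda r\rangle^{-3}$, then $\|\cG S\|_s\lesssim\lambda^{-s-\theta}$.
\item[(iii)] If $|S|\le r^{-s-\theta+\delta}$ with $\delta>0$, then $\|\cG S\|_s\lesssim T^\kappa$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{osc}
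Let $V$ be supported in $\{r\le2/\lambda\}$. Let $\se=h(t)e^{ik\cdot x}$, where $|h|\le1$, $k\in\Z^3$ and $|k|\ge\lambda K$ with $K\ge1$. Write $\cG[\se]V$ for the pointwise product $(\sG*\se)V$. Then
\begin{enumerate}
\item[(i)] $\|\cG(\se V)-\cG[\se]V\|_s\lesssim\lambda^{-s-\theta}K^{-\gamma}|V|_\lambda$;
\item[(ii)] $\|\cG(\se V)-\cG[\se]V\|_s\lesssim\lambda^{-s-\theta}K^{\gamma-\theta-1}|V|_{\lambda,3}$ if $V$ is independent of time;
\item[(iii)] $\|\cG(\se V)\|_s\lesssim\lambda^{-s-\theta}K^{\gamma-\theta}|V|_\lambda$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{tosc}
Let $V$ be independent of time and supported in $\{r\le2/\lambda\}$. Let $|h|\le1$ and $H(t)=\int_0^te^{-\lambda^{2\alpha}(t-t')}h(t')dt'$. Then
\[
\|\cG(hV)\|_s\lesssim\lambda^{-s-\theta}\big(\lambda^{2\alpha}\|H\|_\infty\big)^{1-\gamma/2\alpha}|V|_{\lambda,3}.
\]
\end{lemma}

\subsection{The local result and the decomposition of \eqref{NS}}
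The following theorem says that, besides $u_0$, one may prescribe a function $\rho$ at the origin.

\begin{theorem}\label{local}
Let $\alpha,\sigma,\delta_0$ be as in Theorem \ref{main}, and let $\beta_*=\max(\sigma+\alpha,\frac56)$. There are smooth fields $G_i\in\HH$ with $\sum_i\|G_i\|_{H^\sigma}^2<\delta_0$, a number $s_0$ and a field $\phi\in C_c^\infty(\Omega_1;\R^3)$ with the following property.

Let $B=B_0+\sum_{i\ge1}B_iG_i$, where $B_0$ is a Wiener process with smooth covariance, the $B_i$ are real Brownian motions, and all are independent. For every smooth $u_0\in\HH$ there is a stopping time $\ft\in(0,1]$ such that, for every $\rho\in C^1([0,1])$ with $\rho(0)=0$ and $|\rho'|\le1$, equation \eqref{NS} has an adapted solution $u\in C([0,\ft];H^{\beta_*})$ with
\begin{equation}\label{trace}
\lim_{\lambda\to\infty}\lambda^{3-s_0}\int u(t,x)\cdot\phi(\lambda x)\,dx=\rho(t),\qquad t\in[0,\ft].
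\end{equation}
This solution satisfies the energy equality and is bounded in $L^2$ by a deterministic constant.
\end{theorem}

The solution has the form
\begin{equation}\label{ansatz}
u=z+v+w,\qquad w=U+\Theta U .
\end{equation}
Here $z$ is Gaussian, $v$ is the deterministic flow driven by the mean stress of $z$, $U$ solves a perturbation of the effective equation, and $\Theta$ is a corrector. Each of $z,v,\Theta$ is a sum of pieces supported in the disjoint shells $\Omega_\lambda$, $\lambda\ge\lambda_0$.

\section{Proof of Theorem \ref{local} by homogenization}

\subsection{The building blocks}
The first proposition describes the effective equation. It is proved in Appendix \ref{appA}.

\begin{proposition}\label{eff}
Let $0<s'<s<s_0<\theta$. There are a field $\cA(x)$ of linear maps from $\R^3$ to symmetric matrices and a vector field $E\neq0$, smooth on $\R^3\setminus\{0\}$ and homogeneous of degrees $-\theta$ and $-s_0$, with the following properties. For $\lambda_0\ge8$ put $\cT U=\cG(\mathbf 1_{\{r<2/\lambda_0\}}\cA U)$.
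\begin{enumerate}
\item[(i)] For $\rho$ as in Theorem \ref{local}, $\|(I-\cT)(\rho\chi E)\|_{s'}\le C(\lambda_0)$.
\item[(ii)] There is a causal linear map $\cS:X_{s'}\to X_{s_0}$, independent of $\lambda_0$, such that
\[
\|\cS F\|_{s_0}+\sup r^s|\cS F|\lesssim\|F\|_{s'},\qquad\|(I-\cT)\cS F-F\|_{s'}\le C(\lambda_0)T^\kappa\|F\|_{s'} .
\]
\end{enumerate}
\end{proposition}

Fix $\phi\in C_c^\infty(\Omega_1;\R^3)$ with $\int\phi\cdot E=1$. The next two propositions realize $\cA$ on one shell. It matters that their exponents $c$ and $M$ depend on $\alpha$ alone. The implicit constants may also depend on $\cA$.

\begin{proposition}\label{flow}
There is $c=c(\alpha)\in(0,1]$ such that, for $\lambda\ge8$ and integers $K\ge2$, there are a smooth vector field $v_\lambda(t,x)$, a smooth matrix field $\Theta_\lambda(t,x)$ and a smooth symmetric matrix field $R_\lambda(x)$ with the following properties. They are supported in $\Omega_\lambda$, at distance at least $(5\lambda K)^{-1}$ from its boundary, and
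\begin{gather}
|v_\lambda|_\lambda\lesssim\lambda^\theta K,\qquad\|\Theta_\lambda\|_\infty\lesssim K^{-c},\qquad|\Theta_\lambda|_\lambda\lesssim K,\qquad\|\nabla^jR_\lambda\|_\infty\lesssim_j\lambda^{2\theta}K^2(\lambda K)^j,\label{v0}\\
\Big|\lambda^3\int v_\lambda\cdot\phi(\lambda x)dx\Big|\lesssim\lambda^\theta K^{-c},\label{v1}\\
\|\cG(v_\lambda\otimes v_\lambda+R_\lambda)-v_\lambda\|_{s'}\lesssim\lambda^{\theta-s'}K^{-c},\label{v2}\\
\big\|\cG\big(v_\lambda\odot(U+\Theta_\lambda U)\big)-\Theta_\lambda U-\cG(\mathbf 1_{\Omega_\lambda}\cA U)\big\|_{s'}\lesssim\lambda^{s_0-s'}K^{-c}\|U\|_{s_0}.\label{v3}
\end{gather}
\end{proposition}

\begin{proposition}\label{noise}
There is $M=M(\alpha)\ge2$ with the following property. Let $\varepsilon\in(0,1)$ and use $K=\lceil\lambda^\varepsilon\rceil$ on the shell $\Omega_\lambda$. There are smooth fields $G_{\lambda,1},\dots,G_{\lambda,6}\in\HH$ with
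\begin{equation}\label{z0}
\|G_{\lambda,j}\|_{H^\sigma}\lesssim\lambda^{\sigma+3\alpha-5/2}K^M
\end{equation}
such that, for independent Brownian motions $B_{\lambda,j}$,
\begin{equation}\label{conv}
\sum_j\int_0^te^{-(t-t')A}G_{\lambda,j}\,dB_{\lambda,j}(t')=z_\lambda+\cG\Xi_\lambda ,
\end{equation}
where $z_\lambda,\Xi_\lambda$ are adapted and $z_\lambda\in\HH$ is supported in $\Omega_\lambda$. Moreover, there is an a.s.\ positive stopping time $\ft_1\le1$ such that on $[0,T]$, for all $T\le\ft_1$, $\lambda\ge8$, $\beta\in[0,3]$ and $p\in(1,\infty)$,
\begin{gather}
\|z_\lambda\|_\infty\lesssim\lambda^\theta K^2,\qquad\Big|\lambda^3\int z_\lambda\cdot\phi(\lambda x)dx\Big|\lesssim\lambda^\theta K^{-1},\label{z1}\\
\lambda^{\theta}\|z_\lambda\|_{W^{\beta,p}}+\|\Xi_\lambda\|_{W^{\beta,p}}\lesssim_p\lambda^{2\theta+\beta-3/p}K^M,\label{z2}\\
\|\cG(z_\lambda\otimes z_\lambda+z_\lambda\odot v_\lambda+\Xi_\lambda-R_\lambda)\|_{s'}\lesssim\lambda^{\theta-s'}K^{-1},\label{z3}\\
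\big\|\cG\big(z_\lambda\odot(U+\Theta_\lambda U)\big)\big\|_{s'}\lesssim\lambda^{s_0-s'}K^{-1}\|U\|_{s_0}.\label{z4}
\end{gather}
\end{proposition}

We derive Theorem \ref{local} from these statements before proving them.

\subsection{Construction of $u$}

\subsubsection*{Choice of parameters}
Put $\theta_-=\theta-\varepsilon$ and $\theta_+=\theta+(M+1)\varepsilon$. Our hypotheses give $\beta_*<\frac32-\theta$. Hence we can fix $\varepsilon\in(0,\theta)$ so small that
\begin{equation}\label{eps}
\sigma+3\alpha-\tfrac52+M\varepsilon<0,\qquad\theta_+<1,\qquad\theta_-\Big(\frac3{2\theta_+}-1\Big)>\beta_* .
\end{equation}
Set
\[
\delta=c\varepsilon/6,\qquad s_0=\theta-3\delta,\qquad s=\theta-4\delta,\qquad s'=\theta-5\delta ,
\]
so that $K^{-1}\le K^{-c}\le\lambda^{-6\delta}$, and apply the three propositions. The fields $G_i$ of the theorem are the $G_{\lambda,j}$ with $\lambda\ge\lambda_0$. By \eqref{z0} and \eqref{eps}, $\sum\|G_i\|^2_{H^\sigma}<\delta_0$ for large $\lambda_0$. Let $z,\Xi,v,\Theta,R$ be the sums of the corresponding pieces over $\lambda\ge\lambda_0$.

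\subsubsection*{The fixed point}
Let $z_0=\int_0^te^{-(t-t')A}dB_0$ and $u_{\rm lin}=e^{-tA}u_0+z_0$. The process $z_0$ is $\frac13$-H\"older in time with values in every $H^m$, and $\gamma/2\alpha<\frac13$. So the first time $\ft_0$ at which the $X_0$ norm of $z_0$ on $[0,t]$ reaches $1$ is a positive stopping time. We work pathwise on $[0,T]$ with $T\le\ft_0\wedge\ft_1$. By \eqref{conv}, the mild form of \eqref{NS} is
\begin{equation}\label{mild}
u=u_{\rm lin}+z+\cG(\Xi+u\otimes u).
\end{equation}
With the ansatz \eqref{ansatz} it becomes
\begin{equation}\label{Ueq}
(I-\cT)U=u_{\rm lin}+F_0+\mathcal EU+\cG(w\otimes w),
\end{equation}
where
\[
F_0=\cG\big(\Xi+(z+v)\otimes(z+v)\big)-v,\qquad\mathcal EU=\cG\big((z+v)\odot w\big)-\Theta U-\cT U .
\]
The shells are disjoint and the stresses are absolutely summable in $L^1$. Thus $F_0$ is the sum over $\lambda$ of the expressions in \eqref{v2} and \eqref{z3}, and $\mathcal EU$ is the sum of those in \eqref{v3} and \eqref{z4}. It follows that
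\[
\|F_0\|_{s'}\lesssim\lambda_0^{-\delta},\qquad\|\mathcal EU\|_{s'}\lesssim\lambda_0^{-\delta}\|U\|_{s_0}.
\]
Fix $\lambda_0$ so large that also $\|\mathcal E\cS\|\le\frac14$ on $X_{s'}$. This choice does not involve $u_0$ or $B_0$. Since $\Theta$ is bounded and $2s_0=s'+\theta-\delta$, Lemma \ref{basic}(iii) gives, for $w_i=U_i+\Theta U_i$,
\[
\|\cG(w_1\otimes w_2)\|_{s'}\lesssim T^\kappa\|U_1\|_{s_0}\|U_2\|_{s_0}.
\]

Now put $U=\rho\chi E+\cS F$ with $F\in X_{s'}$. Then \eqref{Ueq} reads
\[
F=u_{\rm lin}+F_0-(I-\cT)(\rho\chi E)-\big[(I-\cT)\cS F-F\big]+\mathcal EU+\cG(w\otimes w).
\]
At $F=0$ the right-hand side has norm at most a deterministic constant $C_0\ge1$, which depends on $u_0$ but not on $\rho$ or $T$. On the ball of radius $2C_0$ its Lipschitz constant is at most $\frac14+C(\lambda_0)C_0T^\kappa$. This is at most $\frac12$ for $T\le T_0$, with a deterministic $T_0\in(0,1]$. So there is a fixed point on $[0,\ft]$, where $\ft=T_0\wedge\ft_0\wedge\ft_1$. All operators are causal, so the Picard iterates and their limit are adapted. We have found an adapted solution of \eqref{mild}. By \eqref{v0} and \eqref{z1} it satisfies
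\begin{equation}\label{ptw}
|u|\le C\,r^{-\theta-2\varepsilon}
\end{equation}
with a deterministic $C$, which gives the $L^2$ bound. By \eqref{mild} it takes values in $\HH$.

\subsubsection*{The value at the origin}
Only the shell $\Omega_\lambda$ contributes to the integral in \eqref{trace}. The term $\rho\chi E$ contributes exactly $\rho(t)$. The terms $\cS F$ and $\Theta U$ contribute $O(\lambda^{s-s_0})$ and $O(K^{-c})$. By \eqref{v1} and \eqref{z1}, $z+v$ contributes $O(\lambda^{3\delta}K^{-c})$. This proves \eqref{trace}.

\subsubsection*{Regularity and energy equality}
Define $p_m$ by $3/p_m=(m+1)\theta_+$, and let $m_*$ be the first index with $p_{m_*}\le2$. Then $m_*\ge1$ and $p_{m_*}>1$. We claim that $u\in L^\infty_tW^{m\theta_-,p_m}$ for $m\le m_*$. For $m=0$ this follows from \eqref{ptw}. By \eqref{z2} and the definition of $\theta_+$,
\[
z\in L_t^\infty W^{m\theta_-,p_m}\quad(m\le m_*),\qquad\Xi\in L_t^\infty W^{m\theta_-,p_{m+1}}\quad(m<m_*).
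\]
If the claim holds for some $m<m_*$, the fractional Leibniz rule \cite{GO} gives
\[
\|u\otimes u\|_{W^{m\theta_-,p_{m+1}}}\lesssim\|u\|_{W^{m\theta_-,p_m}}\|u\|_{L^{p_0}}.
\]
The operator $e^{-tA}\PP\divv$ gains $\theta_-$ derivatives with the integrable bound $t^{-(1+\theta_-)/2\alpha}$. Hence \eqref{mild} gives the claim for $m+1$.

Interpolation between $m=0$ and $m=m_*$ yields $u\in L^\infty_tH^{\beta}$ with $\beta=\theta_-(3/(2\theta_+)-1)>\beta_*$. As $u$ is continuous in time as a distribution, $u\in C([0,\ft];H^{\beta_*})$. Apply It\^o's formula to $\|\Pi_nu\|_{L^2}^2$. Since $\beta_*\ge\frac56$, \eqref{tri} shows that the cubic term tends to $\int(u\cdot\nabla u)\cdot u=0$. Since $\beta_*>\alpha$, the dissipation converges too. This gives the energy equality and proves Theorem \ref{local}.\qed

\subsection{Proof of Proposition \ref{flow}}

\subsubsection{Decomposition of $\cA$}
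Consider the linear maps $U\mapsto(U\cdot\xi)e\otimes e$, with orthonormal $\xi,e$, together with the maps into $\R\,\Id$. They span all linear maps from $\R^3$ to symmetric matrices. Indeed, let $\mathcal B$ be orthogonal to all of them. Then $e\cdot\mathcal B(\xi)e=0$ for $e\perp\xi$, and $\operatorname{tr}\mathcal B(\xi)=0$. Hence $\xi\cdot\mathcal B(\xi)\xi=0$ for all $\xi$. Differentiating this in a direction $e\perp\xi$, and using $\xi\cdot\mathcal B(e)\xi=0$, gives $e\cdot\mathcal B(\xi)\xi=0$. So $\mathcal B=0$.

Rational orthonormal frames are dense. We can therefore fix finitely many rational frames $(\xi_i,\xi_i',e_i)$, $i\ge1$, such that
\[
\cA(x)U=\sum_i\mathsf a_i(x)(U\cdot\xi_i)\,e_i\otimes e_i\pmod{\R\,\Id},
\]
with $\mathsf a_i$ smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $-\theta$. Choose positive integers $n_i$ with $n_i\xi_i,n_i\xi_i'\in\Z^3$ and $n_{i+1}\ge10n_i$.

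\subsubsection{The cell problem}
In this step the variables are $(\tau,y)\in[0,\infty)\times\T^3$, a bar denotes the mean in $y$, and $U$ is a constant vector. For real parameters $a=(a_0,a_1,\dots)$ define the divergence-free field
\[
\Phi=\sum_{i\ge1}\Big(a_i\cos(2n_i\xi_i'\cdot y)\,\xi_i+a_0\cos(n_i\xi_i\cdot y)\cos(n_i\xi'_i\cdot y)\,e_i\Big).
\]
Let $S_1=(-\Delta)^{\alpha-1}(\nabla\Phi+\nabla\Phi^{\top})$, so that $-\divv S_1=A\Phi$. The flow which this stress drives from rest has the expansion
\[
Y_j=\cG S_j,\qquad S_j=\sum_{l=1}^{j-1}Y_l\otimes Y_{j-l}\quad(j\ge2).
\]
In particular $Y_1=(1-e^{-\tau A})\Phi$. Its response to $U$ is given by $\Theta_jU=\cG(D_jU)$, $j=1,2$, where
\[
D_1U=Y_1\odot U,\qquad D_2U=Y_2\odot U+Y_1\odot\Theta_1U,\qquad D_3U=Y_3\odot U+Y_2\odot\Theta_1U+Y_1\odot\Theta_2U .
\]
By induction, all these objects are finite sums of terms
\begin{equation}\label{terms}
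P(a)\,h(\tau)\,e^{ik\cdot y},\qquad k\in\Z^3,
\end{equation}
where $P$ is a nonconstant monomial with a tensor coefficient, and $h$ is a constant plus a sum of polynomials times decaying exponentials. In $Y_j$, $\Theta_j$, $S_1$ and $D_1$ only $k\ne0$ occurs.

\begin{lemma}\label{aka}
We have $\overline{D_2}=0$ for all $\tau$, and
\[
\overline{D_3}(\infty)U=-4^{-1-\alpha}a_0^2\sum_{i\ge1}a_in_i^{-2\theta}(U\cdot\xi_i)\,e_i\otimes e_i .
\]
\end{lemma}

\begin{proof}
The Fourier coefficients of $Y_1$ and $\Theta_1U$ are $h_k\Phi_k$ and $-i(U\cdot k)\tilde h_k\Phi_k$, with scalars $h_k,\tilde h_k$ which depend only on $\tau$ and $|k|$. So $\overline{D_2}U=-i\sum_k(U\cdot k)h_k\tilde h_k\,\Phi_k\odot\Phi_{-k}$. This vanishes because the summand is odd in $k$.

As $\tau\to\infty$, $\cG S$ tends to $-A^{-1}\PP\divv S(\infty)$. Put
\[
Y_1^U=(A+U\cdot\nabla)^{-1}A\Phi,\qquad Y_2^U=-(A+U\cdot\nabla)^{-1}\PP\divv(Y_1^U\otimes Y_1^U),\qquad\mathcal M(U)=\overline{Y_1^U\odot Y_2^U}.
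\]
At $U=0$, $Y_j^U$ has value $Y_j(\infty)$ and derivative $\Theta_j(\infty)$. Hence $\overline{D_3}(\infty)=\mathcal M'(0)$.

Only triples of frequencies of $\Phi$ with sum zero contribute to $\mathcal M$. The frequencies of the $i$th summand have length $\sqrt2n_i$ or $2n_i$, and a nonzero sum of two of them has length at least $n_i$. As $n_{i+1}\ge10n_i$, all three members of a triple belong to one summand. So we may treat one summand. By trilinearity and scaling, which give the factor $a_0^2a_in_i^{-2\theta}$, we may take $a_0=a_i=n_i=1$.

In the coordinates of the frame, $Y_1^U=f(y_2)\xi+g(y_1,y_2)e$ and $Y_2^U=-e\,(A+U\cdot\nabla)^{-1}(f\partial_1g)$. The latter has zero mean in $y_1$, so
\[
\mathcal M(U)=-2\,\overline{g\,(A+U\cdot\nabla)^{-1}(f\partial_1g)}\;e\otimes e .
\]
This is independent of $U\cdot e$, and it is even in $U\cdot\xi'$ by the reflection $y_2\mapsto-y_2$. For $U=U_1\xi$ we have $f=\cos2y_2$ and $g=\re\big(2^\alpha(2^\alpha+iU_1)^{-1}e^{iy_1}\big)\cos y_2$. Using $\cos2y_2\cos y_2=\frac12(\cos y_2+\cos3y_2)$, we get
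\[
\mathcal M(U_1\xi)=-\frac14\,\frac{4^\alpha U_1}{(4^\alpha+U_1^2)^2}\,e\otimes e .\qedhere
\]
\end{proof}

\subsubsection{Definition of $v_\lambda$, $\Theta_\lambda$ and $R_\lambda$}
Let $\ell_0=\frac1{10}K^{-\theta/100}$. Take a cutoff $\psi$ with values in $[0,1]$, supported in $\{1+2\ell_0\le\lambda r\le2-2\ell_0\}$, equal to $1$ on $\{1+3\ell_0\le\lambda r\le2-3\ell_0\}$, and with $|\nabla^j\psi|\lesssim(\lambda/\ell_0)^j$. Put
\[
N=\lambda K,\qquad\omega=K^{-\theta/3},\qquad\text{so that}\quad N^\theta\omega^3=\lambda^\theta .
\]
From now on all cell functions are evaluated at
\[
\tau=N^{2\alpha}t,\qquad y=Nx,\qquad a_0=\psi(x),\qquad a_i=-4^{1+\alpha}n_i^{2\theta}\mathsf a_i(\lambda x)\psi(x).
\]
The monomials in \eqref{terms} are then bounded, are supported in $\operatorname{supp}\psi$, and satisfy $|P(a)|_{\lambda,3}\lesssim K^{3\theta/100}$. By Lemma \ref{aka},
\begin{equation}\label{match}
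\lambda^\theta\,\overline{D_3}(\infty)U=\psi^3\cA U\pmod{\R\,\Id}.
\end{equation}
We define
\[
v_\lambda=N^\theta\sum_{j=1}^6\omega^jY_j,\qquad\Theta_\lambda=\omega\Theta_1+\omega^2\Theta_2,\qquad R_\lambda=N^{2\theta}\Big(\omega S_1-\sum_{j=2}^6\omega^j\,\overline{S_j}(\infty)\Big).
\]
Their sizes are $\lambda^\theta K^{2\theta/3}$, $K^{-\theta/3}$ and $\lambda^{2\theta}K^{5\theta/3}$. A space derivative costs $N$ and a time derivative costs $N^{2\alpha}$. This gives \eqref{v0}. One integration by parts bounds the left side of \eqref{v1} by $\lambda^\theta K^{2\theta/3-1+3\theta/100}$.

\subsubsection{Estimates}
By scaling, applying the frozen operator $\cG[\se]$ of Lemma \ref{osc} to each term \eqref{terms} gives $N^{-\theta}$ times the result of applying $\cG$ in the cell variables.

\smallskip\noindent\emph{Proof of \eqref{v2}.} Since $N^{2\theta}\omega^7=\lambda^{2\theta}\omega$,
\[
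v_\lambda\otimes v_\lambda+R_\lambda=N^{2\theta}\sum_{j=1}^6\omega^j\big(S_j-\overline{S_j}(\infty)\big)+O(\lambda^{2\theta}\omega).
\]
The remainder is supported in $\Omega_\lambda$ and contributes $\lambda^{\theta-s'}\omega$ by Lemma \ref{basic}(i). To the terms with $k\ne0$ we apply Lemma \ref{osc}(ii). Their frozen parts add up to $v_\lambda$. In the terms with $k=0$, $h$ decays exponentially, so Lemma \ref{tosc} applies with $\|H\|_\infty\lesssim N^{-2\alpha}$ and gains $K^{\gamma-2\alpha}=K^{\gamma-\theta-1}$. In both cases the error is bounded by
\[
\lambda^{-s'-\theta}N^{2\theta}\omega\,K^{\gamma-\theta-1+3\theta/100}=\lambda^{\theta-s'}K^{17\theta/12+3\theta/100-1}.
\]
The exponent of $K$ is negative because $\theta<\frac23$.

\smallskip\noindent\emph{Proof of \eqref{v3}.} Let $\|U\|_{s_0}=1$. Then
\[
v_\lambda\odot(U+\Theta_\lambda U)=N^\theta(\omega D_1+\omega^2D_2)U+\lambda^\theta D_3U+O(\lambda^{\theta+s_0}\omega),
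\]
and $|P(a)U|_\lambda\lesssim\lambda^{s_0}K^{3\theta/100}$ by \eqref{compare}. We list the errors, divided by $\lambda^{s_0-s'}$.
\begin{itemize}
\item The remainder gives $\omega$, by Lemma \ref{basic}(i).
\item $D_1$ and $D_2$ have no zero mode. Their frozen parts add up to $\Theta_\lambda U$. Lemma \ref{osc}(i) bounds the error by $K^{2\theta/3-\gamma+3\theta/100}\le K^{-\theta/20}$.
\item $D_3-\overline{D_3}$ gives $K^{\gamma-\theta+3\theta/100}$, by Lemma \ref{osc}(iii).
\item $\overline{D_3}-\overline{D_3}(\infty)$ decays exponentially in $N^{2\alpha}t$. It gives $K^{-2\alpha/q}$, by Lemma \ref{basic}(i).
\item By \eqref{match}, what remains is $\cG\big((\psi^3-\mathbf 1_{\Omega_\lambda})\cA U\big)$. This stress is $O(\lambda^{\theta+s_0})$ and is supported on a set of volume $O(\ell_0\lambda^{-3})$. It gives $\ell_0^{1/q}$, by Lemma \ref{basic}(i).
\end{itemize}
Each error is bounded by a negative power of $K$ which depends only on $\alpha$. This determines $c$.\qed

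\subsection{Proof of Proposition \ref{noise}}

\subsubsection{Construction of the noise}
Let $K'=K^{M_0}$ and $N'=\lambda K'$, with an integer $M_0\ge3$ to be chosen. Below, $K^{O(1)}$ denotes a power of $K$ with an absolute exponent, independent of $M_0$.

In this proof $e_1,\dots,e_6$ are the unit vectors obtained from $(1,\pm1,0)/\sqrt2$ by cyclic permutation. The matrices $e_j\otimes e_j$ form a basis of the symmetric matrices, and their sum is $2\,\Id$. Write $R_\lambda=\sum_jR^j\,e_j\otimes e_j$. Take a constant $\Lambda\approx\lambda^{2\theta}K^2$ with $|R^j|\le\Lambda/2$. Take $\tilde\psi\in C_c^\infty(\Omega_\lambda)$ equal to $1$ on $\operatorname{supp}R_\lambda$, with $|\nabla^i\tilde\psi|\lesssim(\lambda K)^i$. Then $b_j=\tilde\psi\,(\Lambda+R^j)^{1/2}$ satisfies
\begin{equation}\label{squares}
\sum_jb_j^2\,e_j\otimes e_j=R_\lambda+2\Lambda\tilde\psi^2\,\Id,\qquad\|\nabla^ib_j\|_\infty\lesssim_i\lambda^\theta K(\lambda K)^i .
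\end{equation}
Fix pairwise nonparallel $k_j\in\Z^3\setminus\{0\}$ with $k_j\perp e_j$, and put
\[
\Psi_j=\sqrt2\,b_j\sin(N'k_j\cdot x)\,\frac{e_j\otimes k_j-k_j\otimes e_j}{N'|k_j|^2},\qquad\mu_j=|N'k_j|^{2\alpha}.
\]
Since $\Psi_j$ is antisymmetric, $g_j=\divv\Psi_j$ belongs to $\HH$. Moreover,
\begin{equation}\label{gj}
g_j=\sqrt2\,b_j\cos(N'k_j\cdot x)\,e_j+O(\lambda^\theta K^2/K').
\end{equation}
Let $\eta_j$ solve $d\eta_j=-\mu_j\eta_jdt+\sqrt{2\mu_j}\,dB_{\lambda,j}$ with $\eta_j(0)=0$, and define
\[
G_{\lambda,j}=\sqrt{2\mu_j}\,g_j,\qquad z_\lambda=\sum_j\eta_jg_j,\qquad\Xi_\lambda=\sum_j\eta_j(A-\mu_j)\Psi_j .
\]
Then $dz_\lambda+Az_\lambda dt=\sum_jG_{\lambda,j}dB_{\lambda,j}+\PP\divv\Xi_\lambda\,dt$, which is \eqref{conv}.

\subsubsection{The stopping time}
Let $H_j(t)=\int_0^te^{-\lambda^{2\alpha}(t-t')}(\eta_j^2-1)dt'$. Let $\ft_1$ be the minimum of $1$ and the first time at which one of the bounds
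\begin{equation}\label{good}
|\eta_j|<K,\qquad\lambda^{2\alpha}|H_j|<(K')^{-1/2}
\end{equation}
fails for some $\lambda$ and $j$. We show that $\ft_1>0$ a.s.

Covering $[0,1]$ by intervals of length $1/\mu_j$ gives $\mathbb E\sup_{t\le1}|\eta_j|^p\lesssim_p\mu_j$ for every $p$. By It\^o's formula,
\[
(\eta_j^2-1)dt=-(2\mu_j)^{-1}d(\eta_j^2)+(2/\mu_j)^{1/2}\eta_j\,dB_{\lambda,j}.
\]
We integrate by parts in the first term and use the Burkholder--Davis--Gundy inequality in the second. For each $t$ this gives
\[
\big(\mathbb E|\lambda^{2\alpha}H_j(t)|^p\big)^{1/p}\lesssim_p\lambda^{2\alpha}\mu_j^{-1}+\lambda^\alpha\mu_j^{-1/2}\lesssim(K')^{-\alpha}.
\]
While $|\eta_j|\le K$, the function $H_j$ is $2K^2$-Lipschitz. So it suffices to control $H_j$ on a grid whose size is polynomial in $\lambda$. Since $\alpha>\frac12$ and $K\approx\lambda^\varepsilon$, Chebyshev's inequality with large $p$ shows that \eqref{good} fails on $[0,1]$ with probability $O(\lambda^{-1})$. By the Borel--Cantelli lemma it fails for only finitely many pairs $(\lambda,j)$. For each of them it holds near $t=0$ by continuity. Hence $\ft_1>0$.

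\subsubsection{Estimates}
Let $T\le\ft_1$. A derivative of $\Psi_j$ costs $N'$, and its support has volume $O(\lambda^{-3})$. Together with \eqref{good} and $z_\lambda=\divv\sum\eta_j\Psi_j$, this gives \eqref{z0}, \eqref{z1} and \eqref{z2} with $M=4M_0+2$.

Next we claim that
\[
|\Xi_\lambda|\lesssim\lambda^{2\theta}K^{O(1)}(K')^{\theta-1}\langle\lambda r\rangle^{-3}.
\]
For $r\le4/\lambda$, expand $b_j$ in a Fourier series and use
\[
\big||k+l|^{2\alpha}-|k|^{2\alpha}\big|\lesssim|k|^\theta|l|+|l|^{2\alpha},\qquad\sum_l|l|^\beta|\hat b_j(l)|\lesssim\lambda^{\theta+\beta}K^{O(1)}\quad(0\le\beta\le2),
\]
with $k=\pm N'k_j$. For $r>4/\lambda$, use $\Psi_j=0$ and $|A\Psi_j|\lesssim\|\Psi_j\|_{L^1}r^{-3-2\alpha}$. This proves the claim, and Lemma \ref{basic}(ii) bounds $\cG\Xi_\lambda$.

By \eqref{squares} and \eqref{gj}, and up to a scalar function times $\Id$, the field $z_\lambda\otimes z_\lambda+z_\lambda\odot v_\lambda-R_\lambda$ is the sum of
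\begin{itemize}
\item the terms $(\eta_j^2-1)b_j^2\,e_j\otimes e_j$, to which Lemma \ref{tosc} and \eqref{good} apply;
\item terms with frequencies in $N'(\Z^3\setminus\{0\})$ and amplitudes $b_ib_j$ or $b_jv_\lambda$, to which Lemma \ref{osc}(iii) applies with $K'$ in place of $K$;
\item a remainder of size $\lambda^{2\theta}K^{O(1)}/K'$ supported in $\Omega_\lambda$, to which Lemma \ref{basic}(i) applies.
\end{itemize}
So the left side of \eqref{z3} is bounded by
\[
\lambda^{\theta-s'}K^{O(1)}\Big((K')^{\theta-1}+(K')^{-(1-\gamma/2\alpha)/2}+(K')^{\gamma-\theta}\Big).
\]
For \eqref{z4} only the last two types of terms occur. Their amplitudes satisfy $|b_j(U+\Theta_\lambda U)|_\lambda\lesssim\lambda^{\theta+s_0}K^{O(1)}\|U\|_{s_0}$, so we get the bound $\lambda^{s_0-s'}K^{O(1)}(K')^{\gamma-\theta}\|U\|_{s_0}$. Both estimates follow once $M_0$ is large in terms of $\alpha$.\qed

\section{Proof of the main result}

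\begin{proof}[Proof of Theorem \ref{main}]
Let $Q_*=\sum_iG_i\otimes G_i$, with the fields of Theorem \ref{local}, and let $B_0$ have covariance $Q_0$. Then $B$ has covariance $Q_0+Q_*$. For $a\in[0,1]$, apply Theorem \ref{local} with $\rho(t)=at$, and extend the solution by Lemma \ref{extend} to a Leray--Hopf solution $u^a$. Let $\mathcal N_a$ be the set of paths $u$ such that
\[
\lim_{\lambda\to\infty}\lambda^{3-s_0}\int u(1/n,x)\cdot\phi(\lambda x)\,dx=a/n\qquad\text{for all sufficiently large integers }n .
\]
These sets are measurable and pairwise disjoint. For every $T>0$ they depend only on the path on $[0,T]$. By \eqref{trace} and $\ft>0$, we have $u^a\in\mathcal N_a$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{steady}]
Take $f=-\PP\divv R$, which is smooth away from the origin. By \eqref{v0}, $R_\lambda$ satisfies the bound for $\Xi_\lambda$ in \eqref{z2}. With $\beta=\sigma-\alpha+1$ and $p=2$, this bound and \eqref{eps} show that $\|f\|_{H^{\sigma-\alpha}}\to0$ as $\lambda_0\to\infty$. The mild equation is \eqref{mild} with $z=z_0=0$ and $\Xi=R$. For this choice \eqref{z3} and \eqref{z4} are trivial. So Section 3.2 gives a solution for each $\rho(t)=at$, and we continue it as a Leray--Hopf solution. The choice $\sigma=\alpha$ is allowed if $\alpha<\frac58$.
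\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Choose $\beta$ with $\frac52-2\alpha<\beta<\min(\sigma+\alpha,\frac32)$. The stochastic convolution lies in $C_tH^\beta\cap L_t^2H^\alpha$, see \cite[Chapter 5]{DZ}. Multiplication by an $H^\beta$ function loses $\frac32-\beta<\theta$ derivatives on both $H^\beta$ and $H^\alpha$. The operator $\cG$ regains them with a factor $T^\kappa$. The contraction principle therefore gives an adapted solution $u\in C([0,\ft];H^\beta)\cap L^2(0,\ft;H^\alpha)$, with a stopping time $\ft>0$.

Let $\tilde u$ be a Leray--Hopf solution and $y=\tilde u-u$. Put $\alpha'=\frac54-\frac\beta2\in(\frac12,\alpha)$. Apply It\^o's formula to $\|\Pi_nu\|_{L^2}^2$ and $(\Pi_nu,\tilde u)_{L^2}$. By \eqref{tri} with the exponents $\beta,\alpha',\alpha'$, all cubic terms converge as $n\to\infty$. When we combine the result with (L3) for $\tilde u$, the noise terms cancel, and
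\[
\|y(t)\|_{L^2}^2+2\int_0^t\|A^{1/2}y\|_{L^2}^2\le-2\int_0^t\!\!\int(y\cdot\nabla u)\cdot y\lesssim\int_0^t\|u\|_{H^\beta}\|y\|^2_{H^{\alpha'}} .
\]
Since $\alpha'<\alpha$, interpolation and Gr\"onwall's inequality give $y=0$ on $[0,\ft]$.
\end{proof}

\appendix

\section{The effective linear equation}\label{appA}

We prove Proposition \ref{eff}. Until the last step we work on $\R^3$, where the Duhamel operator is denoted by $\tilde\cG$ and its kernel by $\tilde\sG$.

\subsection{The coefficient and its symbol}
Put $b=s+\theta\in(0,\frac43)$ and $a=\theta/(2-b)\in(0,1)$. With $U_r=U\cdot\hat x$ and $U_\perp=U-U_r\hat x$, define
\[
\cA_1(x)U=r^{-\theta}\big((1+a)U_r\,\hat x\otimes\hat x+\hat x\odot U_\perp\big).
\]
Let $Y$ be a real spherical harmonic of degree $n\ge1$, let $L=n(n+1)$, and let $\nabla_S$ be the gradient on the sphere. We use the toroidal and poloidal divergence-free fields
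\[
E_w=r^w\,\hat x\times\nabla_SY\qquad\text{and}\qquad E_w=r^w\big(LY\hat x+(w+2)\nabla_SY\big).
\]
For $-\theta<\re w<0$ and both types,
\begin{equation}\label{symb}
AE_w=m(w)E_{w-2\alpha},\qquad\PP\divv(\cA_1E_w)=p(w)E_{w-2\alpha}.
\end{equation}
All degrees of homogeneity here have real part in $(-3,0)$, so no distribution supported at $0$ appears. We now compute $m$ and $p$.

The formula for the Fourier transform of $r^wY$ \cite[Chapter IV]{SW} and analytic continuation give $A(r^wY)=m_n(w)r^{w-2\alpha}Y$, where
\[
m_n(w)=4^\alpha\Big(\frac{n-w}2\Big)_\alpha\Big(\frac{n+w+3-2\alpha}2\Big)_\alpha,\qquad(\zeta)_\alpha=\frac{\Gamma(\zeta+\alpha)}{\Gamma(\zeta)} .
\]
The Cartesian components of $\hat x\times\nabla_SY$ are harmonics of degree $n$, so $m(w)=m_n(w)$ in the toroidal case. In the poloidal case, $AE_w$ is a multiple of $E_{w-2\alpha}$ by symmetry and homogeneity. Since $x\cdot AU=A(x\cdot U)$ for divergence-free $U$, the multiple is $m(w)=m_n(w+1)$.

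Let $\nu=w-\theta$. For a tangent field $Z$ on the sphere,
\[
\divv(r^\nu Y\hat x\otimes\hat x)=(\nu+2)r^{\nu-1}Y\hat x,\qquad\divv(r^\nu\hat x\odot Z)=r^{\nu-1}\big((\nu+3)Z+\hat x\divv_SZ\big).
\]
In the toroidal case this gives $p(w)=\nu+3$. In the poloidal case $\divv(\cA_1E_w)=r^{\nu-1}(f_1Y\hat x+f_2\nabla_SY)$, with
\[
f_1=L\big((1+a)(\nu+2)-(w+2)\big)=aL(w+s),\qquad f_2=(\nu+3)(w+2).
\]
Writing this field as $pE_{\nu-1}$ plus a multiple of $\nabla(r^\nu Y)$, we find
\begin{equation}\label{ppol}
p(w)=\frac{aL(w+s)-\nu(\nu+3)(w+2)}{L-\nu(\nu+1)} .
\end{equation}

\begin{lemma}\label{sign}
Let $w=-s+i\tau$. For both types,
\[
\re m>0,\qquad|m|\approx(n+|\tau|)^{2\alpha},\qquad\re p\ge0,\qquad|p|\lesssim n+|\tau| .
\]
For fixed $n$, $|\tau|^{-2\alpha}m\to1$ as $|\tau|\to\infty$.
\end{lemma}

\begin{proof}
For $\re\zeta>0$, Euler's product gives $\arg(\zeta)_\alpha=\sum_{j\ge0}\big(\arg(\zeta+j)-\arg(\zeta+j+\alpha)\big)$. Since $\alpha<1$, this lies between $0$ and $\arg\zeta$. The two values of $\zeta$ in $m$ have real parts at least $s/2$ and opposite imaginary parts. So $|\arg m|<\pi/2$. The other claims on $m$ follow from Stirling's formula. The claims on the toroidal $p$ are clear.

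In \eqref{ppol}, $\nu=-b+i\tau$. The denominator is $d_1+i\tau(2b-1)$ and the numerator is $n_1+i\tau n_2$, where
\begin{gather*}
d_1=L+b(1-b)+\tau^2,\qquad n_1=b(3-b)(2-s)+(5-2b-s)\tau^2\ge\tau^2,\\
n_2=aL+\tau^2+s(3-2b)-(1-b)(6-b).
\end{gather*}
As $d_1\gtrsim L+\tau^2$, we get the bound on $|p|$. The sign of $\re p$ is that of $n_1d_1+\tau^2(2b-1)n_2$. So it suffices to show $d_1+(2b-1)n_2\ge0$. If $b\le\frac12$, then $n_2\le L+\tau^2\le d_1$. If $\frac12<b<1$, then $(2b-1)n_2\ge-6(2b-1)(1-b)\ge-\frac34$, while $d_1\ge2$. If $b\ge1$, then $n_2>0$. The inequality follows in each case.
\end{proof}

At the real point $w=-s_0$ we have $m>0$, and the numerator in \eqref{ppol} is $-aL(s_0-s)+O(1)$. Fix a harmonic of such large degree that $p(-s_0)<0$. Set $c_*=-m(-s_0)/p(-s_0)>0$ and $\cA=c_*\cA_1$, and let $E$ be the poloidal field $E_{-s_0}$. Then
\begin{equation}\label{mode}
AE+\PP\divv(\cA E)=0 .
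\end{equation}

\subsection{The resolvent}
Let $\mathbf L=L^2(\R^3,r^{2s-3}dx;\mathbb C^3)$ and $\mathbf M=\{U:r^sU\in L^\infty\}$. For $\zeta=0$ or $|\arg\zeta|\le\frac34\pi$, put
\[
T_\zeta U=-(\zeta+A)^{-1}\PP\divv(\cA U).
\]
The symbol of $(\zeta+A)^{-1}\PP\divv$ has $j$th derivatives $O(|\xi|^{-\theta-j})$, uniformly in $\zeta$. So its kernel is $O(r^{\theta-3})$, and $|T_\zeta U|\lesssim J|U|$, where $Jf=r^{\theta-3}*(r^{-\theta}f)$. Let $f_{j,p}$ be $2^{js}$ times the $L^p$ average of $f$ over $\{2^j\le r<2^{j+1}\}$. Young's inequality on neighbouring shells and the size of the kernel on the others give
\[
(Jf)_{j,p'}\lesssim\sum_l2^{-s|j-l|}f_{l,p}\qquad\text{if }0\le1/p-1/p'<\theta/3 .
\]
Here we used $3-\theta-s>s$. Thus $J$ is bounded on $\mathbf L$ and on $\mathbf M$, and some power $J^l$ maps $\mathbf L$ into $\mathbf M$.

\begin{lemma}\label{res}
There is $\varphi_0>\pi/2$ such that $I-T_\zeta$ is invertible on $\mathbf L$, with uniformly bounded inverse, for $\zeta\neq0$ and $|\arg\zeta|\le\varphi_0$.
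\end{lemma}

\begin{proof}
The range of $T_\zeta$ consists of divergence-free fields, so it suffices to work on that subspace. By expansion in vector spherical harmonics, the subspace is an orthogonal sum of \emph{sectors}, one for each type and each $Y$ in an orthonormal basis. A sector consists of the fields $U=\int\hat g(\tau)E_{-s+i\tau}\,d\tau$. We call $g$, a function of $y=\log r$, the profile of $U$. By Plancherel's theorem, $\|U\|^2_{\mathbf L}$ is a multiple of $\int|\hat g|^2$ in the toroidal case, and of $\int(L+|2-s+i\tau|^2)|\hat g|^2$ in the poloidal case.

Write $T_\zeta=M_\zeta T_0$ with $M_\zeta=A(\zeta+A)^{-1}$. Mikhlin multipliers are bounded on $L^2$ with an $A_2$ weight \cite[Chapter 7]{Gr}, and $r^{2s-3}$ is such a weight. So $M_\zeta$ is uniformly bounded on $\mathbf L$. It commutes with $O(3)$ and hence preserves the sectors. By \eqref{symb}, $T_0$ multiplies $\hat g$ by
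\[
k(\tau)=-c_*\,(p/m)(-s+i\tau)=O\big((n+|\tau|)^{-\theta}\big).
\]
For large $n$ we get $\|T_\zeta\|\le\frac12$. Fix one of the finitely many remaining sectors. By the method of continuity, it suffices to show $\|U\|\lesssim\|F\|$ whenever $U=F+\vartheta T_\zeta U$ with $\vartheta\in[0,1]$.

Let $\mathbf L^j$, $0\le j\le1$, be the sector with the extra weight $\langle\tau\rangle^{2j}$. Then $\mathbf L^1$ is the domain of $x\cdot\nabla$. Since $[x\cdot\nabla,M_\zeta]=-2\alpha M_\zeta(I-M_\zeta)$, the operator $M_\zeta$ is uniformly bounded on $\mathbf L^1$, and by interpolation on $\mathbf L^j$. The operator $T_0$ raises $j$ by $\theta$. Take $l\ge1/\theta$ and put $V=(\vartheta T_\zeta)^{l+1}U$ and $F'=(\vartheta T_\zeta)^lF$. Then
\[
V\in\mathbf L^1,\qquad\|F'\|_{\mathbf L^1}+\|U-V\|\lesssim\|F\|,\qquad V=\vartheta T_\zeta(V+F').
\]
Apply $\zeta+A$ to the last identity. For the profiles $g,f\in H^1(\R)$ of $V,F'$, \eqref{symb} gives
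\[
\zeta e^{2\alpha y}g+(m+\vartheta c_*p)(D)\,g=-\vartheta c_*\,p(D)f ,
\]
where $m(D)$ and $p(D)$ multiply $\hat g$ by $m(-s+i\tau)$ and $p(-s+i\tau)$. Test with $\bar g$ times a cutoff which increases to $1$. We obtain
\[
|\zeta I_1+I_2|\lesssim\|f\|_{H^1}\|g\|_{L^2},\qquad I_1=\int e^{2\alpha y}|g|^2dy,\qquad I_2=2\pi\int(m+\vartheta c_*p)|\hat g|^2d\tau .
\]
By Lemma \ref{sign} and $2\alpha>1$,
\[
\re(m+\vartheta c_*p)\gtrsim\langle\tau\rangle^{2\alpha}\gtrsim|m+\vartheta c_*p| .
\]
So $|\arg I_2|$ stays below a constant less than $\pi/2$. If $\varphi_0$ is close enough to $\pi/2$, then $|\zeta I_1+I_2|\gtrsim|I_2|\gtrsim\|g\|^2_{L^2}$. Hence $\|g\|_{L^2}\lesssim\|F\|$. Finally, $\|V\|\le C\|T_0V\|+C\|F\|$, and $k(\tau)\to0$ gives $C\|T_0V\|\le\frac12\|V\|+C'\|g\|_{L^2}$. So $\|V\|\lesssim\|F\|$, and the same holds for $U$.
\end{proof}

\subsection{The evolution problem}
Let $\mathbf B=\mathbf L\cap\mathbf M$, and choose $l$ such that $J^l$ maps $\mathbf L$ into $\mathbf M$. Then
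\[
W_\zeta=(I-T_\zeta)^{-1}T_\zeta=T_\zeta+\dots+T_\zeta^l+T_\zeta^l(I-T_\zeta)^{-1}T_\zeta
\]
is a bounded holomorphic family of operators on $\mathbf B$ for $|\arg\zeta|<\varphi_0$. As for analytic semigroups, put $\mathcal K(t)=\frac1{2\pi i}\int e^{\zeta t}W_\zeta\,\zeta^{-1}d\zeta$. The contour consists of an arc of radius $1/t$ and two rays at angles $\pm\varphi_1$, where $\pi/2<\varphi_1<\varphi_0$. Then $\|\mathcal K(t)\|+t\|\mathcal K'(t)\|\lesssim1$, and $\mathcal K$ has Laplace transform $W_\zeta/\zeta$.

For $F\in C^\kappa([0,T];\mathbf B)$, extended as a constant after $T$, define
\[
V(t)=\mathcal K(t)F(t)+\int_0^t\mathcal K'(t-t')\big(F(t')-F(t)\big)dt' .
\]
This map is causal, it preserves real fields, and $\sup_{t\le T}\|V(t)\|_{\mathbf B}\lesssim\|F\|_{C^\kappa\mathbf B}$. We have $V=\frac d{dt}(\mathcal K*F)$, by integration by parts for Lipschitz $F$ and by approximation in general. The Laplace transforms therefore satisfy $\hat V=W_\zeta\hat F=T_\zeta(\hat F+\hat V)$. By uniqueness of the Laplace transform,
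\begin{equation}\label{Veq}
V=\tilde\cG\big(\cA(F+V)\big).
\end{equation}

\subsection{Return to the torus}
Let $r_0\in(0,\frac14]$ and $|S|\le r^{-2}+r^{1-s_0}$ on $[0,T]\times\R^3$. We claim that
\begin{equation}\label{loc}
\|\chi\tilde\cG S-\cG(\mathbf 1_{\{r<r_0\}}S)\|_0\le C(r_0)T^\kappa .
\end{equation}
Split $S$ into three parts and use the kernel bounds \eqref{ker}. The part on $\{|y|<r_0\}$ is integrable. It is paired with $\chi(x)\tilde\sG(t,x-y)-\sG(t,x-y)$, which is bounded together with its first derivatives for $t\in(0,1]$. The part on $\{|y|>2\}$ is paired with a kernel which is $O(|y|^{-4})$ together with its first derivatives, and $|y|^{-3-s_0}$ is integrable there. Both contributions are $O(T)$ in $C^1_x$ and Lipschitz in time. The remaining part is bounded and compactly supported, and the proof of Lemma \ref{basic}(i) applies to it. This proves \eqref{loc}.

\begin{proof}[Proof of Proposition \ref{eff}]
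(i) Let $\Sigma=E\otimes x/(3-s_0)$, so that $\divv\Sigma=E$. By \eqref{mode} and $\rho(0)=0$,
\[
\rho(t)E=\int_0^te^{-(t-t')A}\big(\rho'E+\rho AE\big)dt'=\tilde\cG(\rho\cA E-\rho'\Sigma).
\]
By \eqref{loc} with $r_0=2/\lambda_0$, the field $(I-\cT)(\rho\chi E)+\cG(\mathbf 1_{\{r<r_0\}}\rho'\Sigma)$ is bounded in $X_0\subset X_{s'}$. So is its last term, by Lemma \ref{basic}(i).

(ii) Let $F\in X_{s'}$. For $\kappa\le\gamma/2\alpha$ we have $|F(t,x)-F(t',x)|\lesssim r^{-s'-2\alpha\kappa}|t-t'|^\kappa\|F\|_{s'}$. Taking $2\alpha\kappa<s-s'$, we get $\chi F\in C^\kappa([0,T];\mathbf B)$. Let $V$ be the solution of \eqref{Veq} constructed above for $\chi F$, and put $\cS F=F+\chi V$. Then $|\cS F|\lesssim r^{-s}\|F\|_{s'}$. The stress $S=\cA(\chi F+V)$ satisfies $|S|\lesssim r^{-s-\theta}\|F\|_{s'}$, and $V=\tilde\cG S$. Hence \eqref{loc} with $r_0=\frac14$ and Lemma \ref{basic}(iii) bound $\|\chi V\|_{s_0}$. Finally,
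\[
(I-\cT)\cS F-F=\chi\tilde\cG S-\cG(\mathbf 1_{\{r<2/\lambda_0\}}S),
\]
and \eqref{loc} gives the last estimate.
\end{proof}

\section{Estimates for the Duhamel operator}\label{appB}

A dyadic decomposition of the symbol gives, for $t>0$,
\begin{equation}\label{ker}
|\partial_t^i\nabla^j\tilde\sG(t,x)|\lesssim(t^{1/2\alpha}+r)^{-4-2\alpha i-j}.
\end{equation}
By periodization, $\sG$ satisfies the same bounds on $(0,1]\times\T^3$. Both kernels vanish for $t<0$ and jump at $t=0$. Write $\sG=\sum_\ell\sG_\ell$ over dyadic $\ell\lesssim1$, where $\sG_\ell$ is supported in $\{t^{1/2\alpha}+r\lesssim\ell\}$ and satisfies \eqref{ker} with $\ell$ in place of $t^{1/2\alpha}+r$. In particular $\|\sG_\ell\|_{L^1}\lesssim\ell^\theta$. If $\bx,\bx'$ are at distance $d\le\ell$, then
\begin{equation}\label{inc}
|\nabla^j\sG_\ell(\bx-\by)-\nabla^j\sG_\ell(\bx'-\by)|\lesssim\ell^{-4-j}\big(d/\ell+\iota(\by)\big),
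\end{equation}
where $\iota$ is the indicator of the times between $t$ and $t'$. These times fill a fraction $O(d/\ell)$ of the time window. So in each estimate below, replacing the kernel by its increment gains at least a factor $(d/\ell)^\gamma$.

Say that a function $F_\ell$ has \emph{size} $m_\ell$ if it is supported in $\{r\lesssim\ell+1/\lambda\}$, is bounded by $m_\ell$, and has increments bounded by $m_\ell(d/\ell)^\gamma$. Then
\begin{equation}\label{sum}
\Big\|\sum_\ell F_\ell\Big\|_s\lesssim\lambda^{-s-\gamma}\sum_{\ell\le1/\lambda}m_\ell\ell^{-\gamma}+\sum_{\ell>1/\lambda}m_\ell\ell^s .
\end{equation}

\begin{proof}[Proof of Lemma \ref{basic}]
(i) Normalize the supremum to $1$. By H\"older's inequality, $\sG_\ell*S$ has size $\ell^\theta(\lambda\ell)^{-(3+2\alpha)/q}$ for $\ell\le1/\lambda$, and size $\ell^\theta(\lambda\ell)^{-3}$ for $\ell>1/\lambda$. By the choice of $q$, both sums in \eqref{sum} are $O(\lambda^{-s-\theta})$.

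For (ii) and (iii), apply (i) on each shell $\Omega_{\lambda'}$, $\lambda'\ge\frac14$. The resulting sums are
\[
\sum_{\lambda'}(\lambda')^{-s-\theta}\min(1,\lambda'/\lambda)^3\lesssim\lambda^{-s-\theta},\qquad\sum_{\lambda'}(\lambda')^{-\delta}\min\big(1,(\lambda')^{2\alpha}T\big)^{1/q}\lesssim T^\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{osc}]
We may assume that $|k|=N=\lambda K$ and that the relevant norm of $V$ is $1$. Integration by parts shows that $\sG_\ell*\se$ is bounded by $\ell^\theta\langle N\ell\rangle^{-2}$, and that its increments are smaller by $(d/\ell)^\gamma$. The difference in (i) and (ii) is $\sum_\ell F_\ell$, where
\[
F_\ell(\bx)=\int\sG_\ell(\bx-\by)\,\se(\by)\big(V(\by)-V(\bx)\big)d\by .
\]

(i) We use the half-period shift $|\int e^{ik\cdot y}f\,dy|\le\frac12\|f(\cdot+\pi k/|k|^2)-f\|_{L^1}$. For $\ell\le1/N$ we simply have $|F_\ell|\lesssim\ell^\theta(\lambda\ell)^\gamma\le\ell^\theta K^{-\gamma}$. For $1/N<\ell\le1/\lambda$ the shift gives
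\[
|F_\ell|\lesssim\ell^\theta\big(K^{-\gamma}+(\lambda\ell)^\gamma(N\ell)^{-1}\big)\lesssim\ell^\theta K^{-\gamma}.
\]
The increment $F_\ell(\bx)-F_\ell(\bx')$ is the same integral with the kernel increment, plus $(\sG_\ell*\se)(\bx')\big(V(\bx')-V(\bx)\big)$. The last term is bounded by $\ell^\theta\langle N\ell\rangle^{-2}(\lambda d)^\gamma\lesssim\ell^\theta K^{-\gamma}(d/\ell)^\gamma$. So $F_\ell$ has size $\ell^\theta K^{-\gamma}$ for $\ell\le1/\lambda$.

For $\ell>1/\lambda$ we separate the two terms of $F_\ell$. By the shift, $\sG_\ell*(\se V)$ has size $\ell^\theta(\lambda\ell)^{-3}K^{-\gamma}$. By \eqref{compare},
\begin{equation}\label{tail}
\sum_{\ell>1/\lambda}\|(\sG_\ell*\se)V\|_s\lesssim\lambda^{-s}\sum_{\ell>1/\lambda}\ell^\theta(N\ell)^{-2}\lesssim\lambda^{-s-\theta}K^{-2}.
\end{equation}
Now \eqref{sum} and $\gamma<\theta$ give (i).

(ii) For $\ell\le1/\lambda$, the kernel $\sG_\ell(\bx-\by)(V(y)-V(x))$ and its first two $y$-derivatives obey the bounds for $\sG_\ell$, including \eqref{inc}, with the extra factor $\lambda\ell$. Two integrations by parts show that $F_\ell$ has size $\lambda\ell^{1+\theta}\langle N\ell\rangle^{-2}$. As $0<1+\theta-\gamma<2$, the first term of \eqref{sum} is bounded by $\lambda^{1-s-\gamma}N^{\gamma-\theta-1}=\lambda^{-s-\theta}K^{\gamma-\theta-1}$. For $\ell>1/\lambda$, two integrations by parts show that $\sG_\ell*(\se V)$ has size $\ell^\theta(\lambda\ell)^{-3}K^{-2}$, and \eqref{tail} still holds.

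(iii) We have $\sG*\se=\tilde h(t)e^{ik\cdot x}$ with $|\tilde h|+N^{-2\alpha}|\tilde h'|\lesssim N^{-\theta}$. Hence $|\cG[\se]V|_\lambda\lesssim N^{-\theta}K^\gamma$. Now use \eqref{compare}, (i) and $\theta-\gamma<\gamma$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tosc}]
Let $|V|_{\lambda,3}=1$ and $m=\lambda^{2\alpha}\|H\|_\infty\le1$. Since $h=H'+\lambda^{2\alpha}H$, integration by parts in time gives
\[
\cG(hV)=-H\,\PP\divv V+\cG\big(H(\lambda^{2\alpha}-A)V\big).
\]
We have $|H(\lambda^{2\alpha}-A)V|\lesssim m\langle\lambda r\rangle^{-3}$, so Lemma \ref{basic}(ii) handles the second term. For the first, $|\nabla^j\PP\divv V|\lesssim\lambda^{1+j}\langle\lambda r\rangle^{-4-j}$ for $j=0,1$. Also $|H'|\le2$, so the $C^{\gamma/2\alpha}$ seminorm of $H$ is $O(\lambda^{\gamma-2\alpha}m^{1-\gamma/2\alpha})$. These bounds give $\|H\,\PP\divv V\|_s\lesssim\lambda^{-s-\theta}m^{1-\gamma/2\alpha}$.
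\end{proof}

\end{document}
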